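\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\h}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fr}{\mathfrak r}
\newcommand{\sm}{{\mathsf m}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\sD}{\mathscr D}
\newcommand{\sM}{\mathscr M}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
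\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Simple Gelfand-Tsetlin modules of $\mathfrak{sl}(n)$]{Realization of all simple Gelfand-Tsetlin modules of $\mathfrak{sl}(n)$ by localization of highest weight modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We realize every simple Gelfand-Tsetlin module of $\mathfrak{sl}(n)$, for all $n$ and all characters, by localization of a simple highest weight module. The module is reached in at most $\binom{n+1}{3}$ steps, each of which takes the socle of a twisted localization along a root vector. This bound is optimal for every $n$, even if socles are replaced by arbitrary subquotients. We also prove that two simple Gelfand-Tsetlin modules are connected by such steps if and only if they have the same annihilator.
\end{abstract}
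\maketitle

\noindent\textbf{MSC 2020 Classification:} 17B10, 17B35, 14F10.\\
\noindent\textbf{Keywords:} Gelfand-Tsetlin modules, twisted localization, primitive ideals, monodromy.

\tableofcontents

\section{Introduction}

Let $\g$ be a complex reductive Lie algebra with a Cartan subalgebra $\h$. A \emph{weight module} is a $\g$-module on which $\h$ is diagonalizable. The simple weight modules with finite weight multiplicities were classified by Fernando, \cite{Fe}, and Mathieu, \cite{M}. Mathieu's main tool is the \emph{twisted localization} $\cD_f^xM$ of a module $M$, which is spanned by the formal products $f^{x+l}w$. Here $f$ is a root vector, $x\in\C$, $l\in\Z$, and $w\in M$. It turns out that all simple modules with finite weight multiplicities arise from simple highest weight modules through twisted localization. The proof depends on the finiteness of the multiplicities.

For $\mathfrak{sl}(n)$ and $\gl(n)$ there is a much larger class of weight modules, formed by the simple \emph{Gelfand-Tsetlin modules}, \cite{DFO}. On these modules the centers of $U(\gl(1))\subset\dots\subset U(\gl(n))$ act locally finitely, and the weight multiplicities are usually infinite. Futorny, Grantcharov, and Ramirez, \cite{FGR}, classified and realized all simple Gelfand-Tsetlin modules of $\mathfrak{sl}(3)$. They also showed that each of them is a subquotient of a twisted localization of a simple $E_{21}$-injective Gelfand-Tsetlin module. The latter module is taken from their classification, and in general has infinite weight multiplicities itself.

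For arbitrary $n$, the simple Gelfand-Tsetlin modules were parameterized with the aid of KLRW algebras in \cite{KTWWY} and \cite{W}. Silverthorne and Webster, \cite{SW}, gave an algorithm for their multiplicities and proved that they are all canonical modules in the sense of \cite{EMV}. Tableaux realizations were studied in \cite{EMV} and \cite{FGRZ}, and the classification of all simple weight modules of $\mathfrak{sl}(3)$ was recently completed in \cite{GHN}. Localization has been applied to particular families of Gelfand-Tsetlin modules, notably through twisting functors in \cite{FK} and to relation modules in \cite{FHR}. To our knowledge, no analogue of Mathieu's theorem has been available for the whole class.

The purpose of this paper is to prove such an analogue, in an optimal form. Write $\cS_f^xM$ for the socle of $\cD_f^xM$. We show in Theorem \ref{Theorem: realization} that every simple Gelfand-Tsetlin module of $\mathfrak{sl}(n)$ or $\gl(n)$ has the form
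$$
M\ \simeq\ \cS_{f_1}^{x_1}\cdots \cS_{f_r}^{x_r}L\ =\ U(\g)\cdot f_1^{x_1}\cdots f_r^{x_r}v,\qquad r\leq\binom{n+1}{3}.
$$
Here $L$ is a simple highest weight module for some Borel subalgebra containing $\h$, and $v$ is its highest weight vector. All intermediate modules are simple Gelfand-Tsetlin modules. No genericity or integrality assumption is made. By Theorem \ref{Theorem: optimal}, the number $\binom{n+1}{3}$ cannot be lowered for any $n$, even if $M$ is only required to be a subquotient of $\cD_{f_1}^{x_1}\cdots \cD_{f_r}^{x_r}L$. For $\mathfrak{sl}(3)$ the exact number is four. Finally, Theorem \ref{Theorem: annihilator} states that two simple Gelfand-Tsetlin modules are connected by the operations $\cS_f^x$ precisely when their annihilators coincide. Thus one highest weight module for each primitive ideal produces all simple Gelfand-Tsetlin modules. The monomial attached to $M$ is not unique, and we do not construct tableaux bases.

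Our proofs do not use the parameterization of \cite{KTWWY} and \cite{W}. Monomials with complex exponents go back to \cite{MFF}. Geometrically, $\cS_f^x$ is an analogue of Katz's middle convolution, and our reduction resembles his algorithm for rigid local systems, \cite{Ka}. The lower bound combines the method of radial components, \cite{CM}, with the monodromy theorem, \cite{La}.

The paper is organized as follows. Section 2 contains notation and the basic properties of twisted localization. In Section 3 we introduce frames and three moves on them. The realization theorem is proved in Section 4, and the classification up to localization in Section 5. In Section 6 we show that the number of localizations is optimal.

\section{Preliminaries}

We work over $\C$ and fix $n\geq2$. Set $\g=\gl(n)$ and $U=U(\g)$, and let $\h$ be the diagonal Cartan subalgebra. A \emph{root vector} is a matrix unit $E_{ij}$ with $i\neq j$, and Borel subalgebras of $\g$ are assumed to contain $\h$. We regard $\mathfrak{sl}(n)$-modules as $\g$-modules on which the identity matrix acts by zero. All our constructions preserve this condition.

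For a set or sequence $J$ of distinct indices put $\g_J=\Span\{E_{ij}\mid i,j\in J\}$. For a sequence $I=(i_1,\dots,i_k)$ put $\fn_I=\Span\{E_{i_si_t}\mid s<t\}$. We write $\gl_k$ for $\g_{\{1,\dots,k\}}$ and $Z_k$ for the center of $U(\gl_k)$.

\subsection{Index of notations}
\begin{itemize}
\item \S\ref{subsection: GT}. $C_J(u)$; $\Gamma$; $\chi_v$.
\item \S\ref{subsection: localization}. $\cD_f^x$; $\cS_f^x$; links.
\item \S\ref{subsection: moves}. $\omega_i$; frames; beads; top entries.
\item \S\ref{subsection: procedures}. $\fl_j$; $\fr_j$; $\fv_j$; $\sim_{\mathfrak a}$; $\mathcal L$; $\mathcal R$.
\item \S\ref{Section: annihilator}. $L(a)$.
\item \S\ref{subsection: singular module}. $\cB$; $\sD$; $\sM$.
\end{itemize}

\subsection{Gelfand-Tsetlin modules}\label{subsection: GT}
Put $t_{ij}(u)=E_{ij}+\delta_{ij}u$. The \emph{quantum minors} have the two expressions
\begin{align}
t^{a_1\dots a_p}_{b_1\dots b_p}(u)&=\sum_{\sigma\in S_p}\sgn(\sigma)\,t_{a_{\sigma(1)}b_1}(u)\cdots t_{a_{\sigma(p)}b_p}(u-p+1)\label{Equation: column}\\
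&=\sum_{\sigma\in S_p}\sgn(\sigma)\,t_{a_1b_{\sigma(1)}}(u-p+1)\cdots t_{a_pb_{\sigma(p)}}(u),\label{Equation: row}
\end{align}
and they are skew-symmetric in the upper and in the lower indices, see \cite[\S1.6]{Mo}. The coefficients of the \emph{Capelli determinant} $C_J(u)=t^J_J(u)$ generate the center of $U(\g_J)$. If a central character sends $C_J(u)$ to $\prod_s(u+a_s)$, we call the numbers $a_s$ its \emph{entries}. For a highest weight vector of weight $(\mu_1,\mu_2,\dots)$ the entries are $\mu_s-s+1$.

The \emph{Gelfand-Tsetlin subalgebra} $\Gamma$ is generated by $Z_1,\dots,Z_n$. A tableau $v=(v_{kj})_{1\le j\le k\le n}$ defines the character $\chi_v$ of $\Gamma$ whose restriction to $Z_k$ has entries $v_{k1},\dots,v_{kk}$. A \emph{Gelfand-Tsetlin module} is a finitely generated $U$-module on which $\Gamma$ acts locally finitely. A simple module is Gelfand-Tsetlin if and only if it contains an eigenvector of $\Gamma$, \cite{DFO}. Such a module is a weight module, and every simple weight module with finite weight multiplicities is Gelfand-Tsetlin.

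\subsection{Twisted localization}\label{subsection: localization}
We refer to \cite{De} and \cite{M} for the following construction. Let $f$ be a root vector, $x\in\C$, and $M$ a $U$-module. The \emph{twisted localization} of $M$ is the space $\cD_f^xM=f^x\C[f^{\pm1}]\otimes_{\C[f]}M$ with the action
\begin{equation}\label{Equation: action}
\xi\cdot f^yw=\sum_{i\geq0}\binom{y}{i}f^{y-i}\,\big((-\ad f)^i\xi\big)\,w,\qquad \xi\in U,\ y\in x+\Z,\ w\in M.
\end{equation}
It is the twist of $\cD_fM:=\cD^0_fM$ by an automorphism of $U[f^{-1}]$. The functor $\cD_f^x$ is exact, depends only on $x+\Z$, and satisfies $\cD_f^x\cD_f^{x'}\simeq\cD_f^{x+x'}$. The same formula defines it on modules over any Lie subalgebra containing $f$. If $f$ and $w$ have weights $\beta$ and $\mu$, then $f^yw$ has weight $\mu+y\beta$.

\begin{remark}\label{Remark: inheritance}
By (\ref{Equation: action}), if $w$ is killed by an $\ad f$-stable subspace of $U$, then so is $f^yw$. In particular, if $w$ is an eigenvector of an element commuting with $f$, then $f^yw$ is an eigenvector with the same eigenvalue. Both statements also hold for the ordinary powers $f^lw\in M$.
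\end{remark}

On a simple module a root vector acts either injectively or locally nilpotently, because the vectors killed by its powers form a submodule.

\begin{lemma}\label{Lemma: socle}
Let $M$ be a simple module on which $f$ is injective, and let $X=\cD_f^xM$.
\begin{itemize}
\item[(i)] If $X'\subset X$ is a nonzero submodule and $w\in X$, then $f^lw\in X'$ for all large $l$. In particular, $X$ has at most one simple submodule.
\item[(ii)] If $0\ne w\in X$ and $w\in Uf^lw$ for all $l\geq0$, then $Uw$ is simple.
\item[(iii)] If $M'\subset X$ is simple, then $M$ is the simple submodule of $\cD_f^{-x}M'$, and $\Ann M'=\Ann M$.
\end{itemize}
\end{lemma}
\begin{proof}
Every nonzero $U[f^{-1}]$-submodule of $\cD_fM$ meets $M$. So $\cD_fM$ and its twist $X$ are simple $U[f^{-1}]$-modules. Hence $\cD_fX'=X$, which gives (i). By (i), the vector $w$ in (ii) lies in every nonzero submodule, so $Uw$ is simple. In (iii) we have $\cD_f^{-x}M'=\cD_f^{-x}X=\cD_fM\supset M$. Remark \ref{Remark: inheritance} gives $\Ann M\subset\Ann M'$, and the opposite inclusion follows by symmetry.
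\end{proof}

\begin{definition}
If $M$ is simple and $\cD_f^xM$ has a simple submodule, we denote that submodule by $\cS_f^xM$. The passage from $M$ to $\cS_f^xM$ is a \emph{link along $f$}. Two simple modules are \emph{linked} if, up to isomorphism, they are joined by a finite chain of links.
\end{definition}

By Lemma \ref{Lemma: socle}(iii) every link can be reversed, so this is an equivalence relation.

\section{Frames in simple weight modules}

\subsection{Frames and moves}\label{subsection: moves}
The \emph{color} of a complex number is its class in $\C/\Z$. On a simple weight module $M$ all eigenvalues of $E_{ii}$ have the same color, which we denote by $\omega_i$.

\begin{definition}
A \emph{frame of size $k$} in a simple weight module $M$ is a triple $(I,m,w)$. Here $I=(i_1,\dots,i_k)$ is a sequence of distinct indices, $m$ is an index not in $I$, and $w\in M$ is a nonzero weight vector such that
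$$
\fn_Iw=0,\qquad C_J(u)w=(u+a_1)\cdots(u+a_{k+1})w,\qquad J=I\cup\{m\},
$$
for some $a_s\in\C$. These numbers are the \emph{top entries} of the frame. For $k\ge1$, the frame is \emph{left free} if $E_{i_1m}$ is injective on $M$, and \emph{right free} if $E_{mi_k}$ is injective on $M$.
\end{definition}

We picture a frame as a row of $k$ \emph{beads} of colors $\omega_{i_1},\dots,\omega_{i_k}$. Twisting $M$ by the automorphism $E_{ij}\mapsto-E_{ji}$ and reversing $I$ takes frames to frames. It changes the signs of the colors of all beads and top entries, and it exchanges left and right. Hence every statement below has a mirror image, which we will use freely. In proofs we rename the indices so that $I=(1,\dots,k)$ and $m=k+1$.

\begin{lemma}\label{Lemma: moves}
Let $(I,m,w)$ be a frame in $M$.
\begin{itemize}
\item[(i)] \emph{(Swap.)} Suppose that $\omega_{i_s}\neq\omega_{i_{s+1}}$. Let $f=E_{i_{s+1}i_s}$ and $x\in\omega_{i_s}-\omega_{i_{s+1}}$. Then $\cS_f^xM$ exists and has a frame $(I,m,f^yw)$ with the same top entries, in which the two beads are exchanged. Repeating the swap gives back $M$.
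\item[(ii)] \emph{(Recoloring.)} Suppose that the frame is left free, and let $c$ be any color. Let $f=E_{i_1m}$ and $x\in c-\omega_{i_1}$. Then $\cS_f^xM$ exists and has a left free frame $(I,m,f^yw)$ with the same top entries. Its first bead has color $c$, and the other beads are unchanged.
\item[(iii)] \emph{(Deletion.)} Suppose that the frame is not left free. Then $M$ has a frame $((i_2,\dots,i_k),m,w')$, where $w'=E_{i_1m}^lw$ is killed by $E_{i_1j}$ for all $j\in J\setminus\{i_1\}$. Its multiset of top colors is obtained from the old one by removing one copy of $\omega_{i_1}$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $\mu$ be the weight of $w$ and put $e=E_{s,s+1}$. Since $\mu_s-\mu_{s+1}\notin\Z$, no power of $f$ kills $w$, so $f$ is injective on $M$. We have
\begin{equation}\label{Equation: sl2}
e\cdot f^yw=y(\mu_s-\mu_{s+1}-y+1)f^{y-1}w.
\end{equation}
Take $y=\mu_s-\mu_{s+1}+1$. Then $f^yw$ is killed by $e$. It is also killed by the other root vectors of $\fn_I$, because they span an $\ad f$-stable space. By (\ref{Equation: sl2}), $e^lf^{y+l}w$ is a nonzero multiple of $f^yw$ for every $l\ge0$, so Lemma \ref{Lemma: socle}(ii) applies. The second swap is the operation $\cS_f^{-x}$, and the last assertion follows from Lemma \ref{Lemma: socle}(iii).

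For (ii) and (iii) we expand $C_J(u)$ by (\ref{Equation: row}) with the upper index $1$ in the last place. If a vector $w'$ is killed by $E_{12},\dots,E_{1k}$ and $E_{11}w'=tw'$, we obtain
\begin{equation}\label{Equation: Capelli}
C_J(u)w'\in(u+t)\,C_{J\setminus\{1\}}(u-1)w'+U[u]\,E_{1m}w'.
\end{equation}

(ii) The element $f$ commutes with $\fn_I$ and with $C_J(u)$. Choose $y\in x+\Z$ such that none of the $E_{11}$-eigenvalues $\mu_1+y+l$ of the vectors $f^{y+l}w$, $l\geq0$, is a top entry. Apply (\ref{Equation: Capelli}) to $w'=f^{y+l}w$ and $u=-t$. It gives $f^{y+l}w\in Uf^{y+l+1}w$, and Lemma \ref{Lemma: socle}(ii) applies again.

(iii) Here $E_{1m}$ is locally nilpotent. Let $w'$ be the last nonzero vector of the form $E_{1m}^lw$. By (\ref{Equation: Capelli}),
$$
\textstyle\prod_s(u+a_s)\,w'=(u+t)\,C_{J\setminus\{1\}}(u-1)w'.
$$
Hence $t$ is a top entry, and the new top entries are the remaining ones increased by $1$.
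\end{proof}

The \emph{moves} are the operations of Lemma \ref{Lemma: moves} and their mirror images. A swap or a recoloring costs one link, and a deletion costs none. The module produced by a move does not depend on the vector $w$.

\begin{lemma}\label{Lemma: after moves}
Let $w'$ be the vector obtained from a frame $(I,m,w)$ by a sequence of moves, and let $J=I\cup\{m\}$. Then $\fn_Iw'=0$. If all beads have been deleted, then $w'$ is a highest weight vector for a Borel subalgebra of $\g_J$.
\end{lemma}
\begin{proof}
Suppose that an index $i$ is deleted on the left, and let $J'$ be the set of remaining indices, including $m$. The vector is then killed by $\Span\{E_{ij}\mid j\in J'\}$. This space is $\g_{J'}$-stable and all later moves use root vectors of $\g_{J'}$. So it kills all later vectors, by Remark \ref{Remark: inheritance}. For an index deleted on the right the same holds for $\Span\{E_{ji}\mid j\in J'\}$. Together with the definition of a frame, this gives $\fn_Iw'=0$. If $s$ beads are deleted on the left and $k-s$ on the right, then $w'$ is killed by $\fn_{(i_1,\dots,i_s,m,i_{s+1},\dots,i_k)}$.
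\end{proof}

\subsection{A bead that is alone in its color}
The next lemma is our means of forcing a deletion.

\begin{lemma}\label{Lemma: wall}
Let $(I,m,w)$ be a left free frame whose first bead has color $c$. Suppose that no other bead has color $c$, and that some top entry $a$ has color $c$. Move the first bead to the last position by $k-1$ swaps. Then the resulting frame is not right free.
\end{lemma}
\begin{proof}
Put $e=E_{1m}$, $\fu=\Span\{E_{12},\dots,E_{1k}\}$, and $\fu^-=\Span\{E_{21},\dots,E_{k1}\}$. A subscript $t$ denotes the $t$-eigenspace of $E_{11}$, and a superscript $\fu$ denotes the vectors killed by $\fu$. Replacing $w$ by $e^lw$, we may assume that its $E_{11}$-eigenvalue lies in $a+\Z_{>0}$. Let $X=U(\g_J)w\subset\widetilde X=\cD_eX$. On both modules $\fn_I$ acts locally nilpotently and $C_J(-a)$ acts by zero.

\medskip\noindent{\it Step 1. Decomposition over $\g_I$.} Let $Y$ be $X$ or $\widetilde X$. As a $\g_I$-module, $Y$ is a union of modules from category $\mathcal O$. Every central character of $\g_I$ that occurs in $Y$ has exactly one entry of color $c$. Let $Y[t]$ be the sum of the generalized eigenspaces for which this entry is $t$, so that $Y=\bigoplus_{t\in c}Y[t]$.

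A highest weight vector in any subquotient of $Y[t]$ has $E_{11}$-eigenvalue $t$. Hence $Y[t]$ is generated by $Y[t]_t$, and its $E_{11}$-eigenvalues lie in $t-\Z_{\ge0}$. Every nonzero $E_{11}$-eigenspace in $Y[t]^{\fu}$ contains a highest weight vector, so $Y[t]^\fu=Y[t]_t$. Therefore
\begin{equation}\label{Equation: decomposition}
Y[t]=U(\fu^-)Y^\fu_t,\qquad Y=Y^\fu\oplus\fu^-Y.
\end{equation}

\medskip\noindent{\it Step 2. We have $X[t]=0$ for $t\in a-\Z_{\geq0}$.} Let $w'\in\widetilde X^\fu_a$. Expand $C_J(-a)w'$ along the first column by (\ref{Equation: column}). The term beginning with $E_{11}-a$ vanishes, and the terms beginning with $E_{21},\dots,E_{k1}$ lie in $\fu^-\widetilde X$. The remaining term is $\pm E_{m1}\,t^{1\dots k}_{2\dots m}(-a-1)w'$. Expanding this minor by (\ref{Equation: row}), with the upper index $1$ in the last place, we get
$$
0=C_J(-a)w'\equiv\pm E_{m1}\,e\,C_{\{2,\dots,k\}}(-a-2)\,w'\pmod{\fu^-\widetilde X},
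$$
where $C_\emptyset=1$. The operator $C_{\{2,\dots,k\}}(-a-2)$ is locally finite on $\widetilde X^\fu_a$. Its eigenvalues have the form $\prod_{j=2}^k(b_j-a-2)$ with $b_j\in\omega_j\neq c$, so it is bijective. Also, $e$ maps $\widetilde X^\fu_a$ onto $\widetilde X^\fu_{a+1}$. Thus $E_{m1}\widetilde X^\fu_{a+1}\subset\fu^-\widetilde X$. Since $E_{m1}$ commutes with $\fu^-$, (\ref{Equation: decomposition}) implies
$$
E_{m1}\widetilde X_{a+1}\subset\fu^-\widetilde X.
$$
The only root vectors of $\g_J$ that lower the $E_{11}$-eigenvalue are $E_{21},\dots,E_{m1}$. By the PBW theorem and the choice of $w$,
$$
X_a\subset\fu^-X+E_{m1}X_{a+1}\subset\fu^-\widetilde X.
$$
So $X_a^\fu=0$ by (\ref{Equation: decomposition}). For $t\in a-\Z_{\ge0}$ the operator $e^{a-t}$ embeds $X^\fu_t$ into $X_a^\fu$, and hence $X[t]=0$.

\medskip\noindent{\it Step 3. Conclusion.} Let $w''$ be the vector of the final frame. The module $U(\g_J)w''$ is contained in an iterated twisted localization of $X$ along root vectors of $\g_I$. These commute with the center of $U(\g_I)$. By Step 2, every central character of $\g_I$ that occurs in $U(\g_J)w''$ has its entry of color $c$ in $a+\Z_{>0}$.

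Suppose that $E_{mk}$ is injective. Since it commutes with $\fn_I$, all $E_{mk}^lw''$ are highest weight vectors of $\g_I$. The entry of color $c$ is now the $k$th one, and it decreases by $1$ whenever $l$ increases by $1$. This is a contradiction.
\end{proof}

\begin{corollary}\label{Corollary: flush}
Suppose that, in a frame of size $k\geq1$, the color $c$ occurs among the top entries but not among the beads. Then one bead can be deleted at a cost of at most $k$ links, in such a way that no remaining bead has color $c$.
\end{corollary}
\begin{proof}
If the frame is not left free, delete the first bead. Otherwise recolor it with $c$ and move it to the last position. By Lemma \ref{Lemma: wall} it can be deleted there.
\end{proof}

\section{Realization of all simple Gelfand-Tsetlin modules}

\subsection{The left and the right procedure}\label{subsection: procedures}
Two beads of the same color cannot be swapped, so singular characters require more work. In this subsection $I=(1,\dots,k)$ and $m=k+1$. Define the Lie subalgebras
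\begin{align*}
\fl_j&=\Span\{E_{il},\ E_{im}\mid i,l\leq j\},\\
\fr_j&=\Span\{E_{il},\ E_{ml}\mid j\leq i,l\leq k\},\\
\fv_j&=\Span\{E_{il}\mid i\leq j<l\leq k\}\subset\fn_I.
\end{align*}
Both $\fl_j$ and $\fr_{j+1}$ normalize $\fv_j$, and $[\fl_j,\fr_{j+1}]\subset\fv_j$. For a Lie subalgebra $\mathfrak a$ and simple $U$-modules $M,M'$ we write $M\sim_{\mathfrak a}M'$ if $M$ and $M'$ have isomorphic nonzero $\mathfrak a$-submodules.

\begin{lemma}\label{Lemma: independence}
Let $M$ and $M'$ be simple $U$-modules.
\begin{itemize}
\item[(i)] Suppose that $M\sim_{\mathfrak a}M'$, and let $f\in\mathfrak a$ be a root vector. Then $f$ is injective on both modules or on neither. If $\cS_f^xM$ and $\cS_f^xM'$ exist, then $\cS_f^xM\sim_{\mathfrak a}\cS_f^xM'$.
\item[(ii)] Suppose that $\fv_j$ kills a nonzero vector of $M$. If $M'$ is obtained from $M$ by links along root vectors of $\fr_{j+1}$, then $M\sim_{\fl_j}M'$. The same holds with $\fl_j$ and $\fr_{j+1}$ interchanged.
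\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $Y$ be a common nonzero $\mathfrak a$-submodule. The element $f$ cannot be both injective and locally nilpotent on $Y$, which proves the first assertion. The $\mathfrak a$-module $\cD_f^xY$ embeds into $\cD_f^xM$ and into $\cD_f^xM'$. For $0\neq w\in Y$ and large $l$, the vector $f^{x+l}w$ is mapped into both socles, by Lemma \ref{Lemma: socle}(i). It generates a common $\mathfrak a$-submodule.

(ii) Let $\fv_jw=0$, $w\ne0$, and put $Y=U(\fl_j)w$. Then $\fv_jY=0$. Consider a link along $f\in\fr_{j+1}$. For $\xi\in\fl_j$ and $i\geq1$ we have $(\ad f)^i\xi\in\fv_j$. By (\ref{Equation: action}), the injective map $Y\to\cD_f^xM$, $w'\mapsto f^{x+l}w'$, is $\fl_j$-linear, and its image is killed by $\fv_j$. Since $Y$ is cyclic, the image lies in $\cS_f^xM$ for large $l$. Repeating this for each link, we embed $Y$ into $M'$. The other case is identical.
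\end{proof}

Fix a frame in $M$ and two different colors $c$ and $c'$. We name each bead by its initial position. The \emph{left procedure} treats the beads of color $c$ one at a time, from left to right. The bead is first moved to the left end by swaps. It is then recolored with $c'$ if the frame is left free, and deleted otherwise. The swaps are allowed, because all beads to the left of the treated one have colors different from $c$. Let $\mathcal L$ be the set of beads that are recolored. The \emph{right procedure} is the mirror image, applied to the same initial frame. It defines a set $\mathcal R$.

\begin{lemma}\label{Lemma: disjoint}
Suppose that $p$ beads and at least $p$ top entries have color $c$. Then $\mathcal L\cap\mathcal R=\emptyset$. In particular, $|\mathcal L|+|\mathcal R|\leq p$.
\end{lemma}
\begin{proof}
Suppose that $j\in\mathcal L\cap\mathcal R$. Apply the right procedure to the beads of color $c$ to the right of $j$, and call the resulting module $M_1$. In $M_1$, apply the left procedure to the beads of color $c$ to the left of $j$, and call the result $M_2$. In the frame of $M_2$ the bead $j$ is the only one of color $c$. At most $p-1$ beads have been deleted, so some top entry still has color $c$.

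The links from $M$ to $M_1$ are along root vectors of $\fr_{j+1}$. Hence $M\sim_{\fl_j}M_1$ by Lemma \ref{Lemma: independence}(ii), and the first $j$ beads have the same colors in both modules. Run the left procedure in $M$ and in $M_1$ simultaneously, up to the test of freeness for the bead $j$. All links and tests involve only root vectors of $\fl_j$. By Lemma \ref{Lemma: independence}(i) and induction, the two runs make the same moves and all tests have the same outcome. Since $j\in\mathcal L$, moving the bead $j$ of $M_2$ to the left end gives a left free frame in some module $M_3$.

The links from $M_1$ to $M_2$ are along root vectors of $\fl_{j-1}$, and $\fv_{j-1}$ kills a nonzero vector of $M_1$ by Lemma \ref{Lemma: after moves}. Hence $M_1\sim_{\fr_j}M_2$. Since $j\in\mathcal R$, moving the bead $j$ of $M_1$ to the right end gives a right free frame. By Lemma \ref{Lemma: independence}(i), the same is true in $M_2$.

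Now move the first bead of $M_3$ to the right end. Swaps are reversible, so we pass through $M_2$ and arrive at a right free frame. This contradicts Lemma \ref{Lemma: wall}.
\end{proof}

\subsection{Reduction to highest weight modules}

\begin{proposition}\label{Proposition: count}
All beads of a frame of size $k$ can be deleted at a total cost of at most $\binom{k+1}{2}$ links.
\end{proposition}
\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. There are $k+1$ top entries and $k$ beads. So there is a color $c$ carried by $p$ beads and by more than $p$ top entries. If $p=0$, apply Corollary \ref{Corollary: flush} and the induction hypothesis.

Let $p\geq1$ and $r=|\mathcal L|$. Let $A$ be the number of pairs that consist of a bead of color $c$ and a bead of another color to its left. In the left procedure, a bead $j$ of color $c$ is swapped with the beads to its left that had another color initially, and with the elements of $\mathcal L$ smaller than $j$. One more link is used if $j\in\mathcal L$. The total cost is
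$$
A+\sum_{i\in\mathcal L}\#\{j\geq i\mid j\text{ has color }c\}\ \leq\ A+\sum_{s=1}^r(p-s+1).
$$
After the procedure there are $k-p+r$ beads, none of color $c$, and more than $r$ top entries of color $c$. A deletion removes only one top entry, so we can apply Corollary \ref{Corollary: flush} $r$ times. This costs at most $\sum_{s=1}^r(k-p+s)$ links. Altogether we reach a frame of size $k-p$ with at most
$$
A+|\mathcal L|(k+1)
$$
links. Starting with the right procedure instead, we reach a frame of size $k-p$ with at most
$$
p(k-p)-A+|\mathcal R|(k+1)
$$
links. By Lemma \ref{Lemma: disjoint}, the sum of these two numbers is at most $p(2k-p+1)$. So one of them is at most
$$
\frac{p(2k-p+1)}2=\binom{k+1}2-\binom{k-p+1}2,
$$
and the induction hypothesis finishes the proof.
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}\label{Theorem: realization}
Let $M$ be a simple Gelfand-Tsetlin module of $\gl(n)$ or $\mathfrak{sl}(n)$. There exist a simple highest weight module $L$ for some Borel subalgebra, with highest weight vector $v$, an integer $0\le r\leq\binom{n+1}3$, root vectors $f_1,\dots,f_r$, and $x_1,\dots,x_r\in\C$ such that
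$$
M\ \simeq\ \cS_{f_1}^{x_1}\cdots \cS_{f_r}^{x_r}L\ =\ U\cdot f_1^{x_1}\cdots f_r^{x_r}v\ \subset\ \cD_{f_1}^{x_1}\cdots \cD_{f_r}^{x_r}L.
$$
The modules $L$ and $\cS_{f_i}^{x_i}\cdots \cS_{f_r}^{x_r}L$ are simple Gelfand-Tsetlin modules with the same annihilator as $M$.
\end{theorem}
\begin{proof}
Say that a nonzero weight vector $w$ has \emph{level $k$} if it is killed by $\fn_I$ for some ordering $I$ of $\{1,\dots,k\}$, and is an eigenvector of $Z_j$ for all $j>k$. Such a vector spans its weight space in $U(\gl_k)w$, so it is an eigenvector of $\Gamma$. Conversely, every eigenvector of $\Gamma$ has level $1$.

If a vector $w$ of a simple module has level $k<n$, then $(I,k+1,w)$ is a frame of size $k$. Apply Proposition \ref{Proposition: count} to it. All moves use root vectors of $\gl_{k+1}$, which commute with $Z_j$ for $j>k$. By Remark \ref{Remark: inheritance} and Lemma \ref{Lemma: after moves}, all intermediate vectors have level $k$ and the last one has level $k+1$. In particular, all intermediate modules are Gelfand-Tsetlin.

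Starting from $M$, we reach a simple module $L$ with a vector $v$ of level $n$ after at most
$$
\sum_{k=1}^{n-1}\binom{k+1}2=\binom{n+1}3
$$
links. Thus $L$ is a highest weight module. By Lemma \ref{Lemma: socle}(iii) the chain can be reversed and the annihilator is constant along it. The inclusion follows from the exactness of $\cD_f^x$. Finally, increase $x_r,\dots,x_1$, in this order, by sufficiently large integers. By Lemma \ref{Lemma: socle}(i), the nonzero vector $f_1^{x_1}\cdots f_r^{x_r}v$ then lies in the simple module $\cS_{f_1}^{x_1}\cdots \cS_{f_r}^{x_r}L$, and so generates it.
\end{proof}

\begin{example}
Let $n=3$, and let $M$ have a character $\chi_v$ such that the six entries of $v$ have different colors. Then only Corollary \ref{Corollary: flush} is needed, and the links from $M$ are along $E_{12},E_{23},E_{12},E_{23}$. Hence $M$ is generated by a vector $E_{12}^{x_1}E_{23}^{x_2}E_{12}^{x_3}E_{23}^{x_4}w$, where $w$ is the lowest weight vector of a simple lowest weight module.
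\end{example}

\section{Classification of simple Gelfand-Tsetlin modules up to localization}\label{Section: annihilator}

It remains to decide which highest weight modules are linked. For $a=(a_1,\dots,a_n)\in\C^n$, let $L(a)$ be the simple module of highest weight $(a_i+i-1)_i$ with respect to the standard Borel subalgebra. For numbers of the same color we write $x\leq y$ if $y-x\in\Z_{\geq0}$. We use Joseph's classification of primitive ideals, with the equality of Robinson-Schensted tableaux expressed through Knuth relations.

\begin{theorem}[Joseph, \cite{Jo}; see also \cite{Br}, \S1]\label{Theorem: Joseph}
We have $\Ann L(a)=\Ann L(b)$ if and only if $b$ is obtained from $a$ by a sequence of operations of the following two kinds:
\begin{itemize}
\item[(a)] exchange two adjacent entries of different colors;
\item[(b)] apply to three adjacent entries of the same color one of the relations $(z,x,y)\leftrightarrow(x,z,y)$ for $x\leq y<z$, or $(y,x,z)\leftrightarrow(y,z,x)$ for $x<y\leq z$.
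\end{itemize}
\end{theorem}

We realize these operations in small Levi subalgebras, by means of the next lemma.

\begin{lemma}\label{Lemma: lifting}
Let $\fu$ be the nilradical of a parabolic subalgebra with Levi factor $\mathfrak a=\g_J+\h$. Let $M$ be a simple $U$-module, and let $Y\subset M$ be a simple weight $\mathfrak a$-submodule killed by $\fu$. If $f\in\g_J$ and $Y'=\cS_f^xY$ exists, then $M'=\cS_f^xM$ exists, $Y'\subset M'$, and $\fu Y'=0$. If $Y'$ has finite weight multiplicities, then so does $M'$.
\end{lemma}
\begin{proof}
The element $f$ is injective on $Y$, and hence on $M$. Any nonzero vector of $Y'\subset\cD_f^xM$ satisfies the hypothesis of Lemma \ref{Lemma: socle}(ii), and it is killed by $\fu$ by Remark \ref{Remark: inheritance}. The last assertion holds because $M'$ is a quotient of the module parabolically induced from $Y'$.
\end{proof}

\begin{lemma}\label{Lemma: Weyl}
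Let $L$ be the simple $\fb$-highest weight module of highest weight $\lambda$, and let $\sigma\in S_n$. Then $L$ is linked to the simple $\sigma\fb$-highest weight module of highest weight $\sigma\lambda$, through modules with finite weight multiplicities.
\end{lemma}
\begin{proof}
We may assume that $\sigma$ is the reflection in a simple root of $\fb$. Let $e,h,f$ be the corresponding $\mathfrak{sl}(2)$-triple, $\mathfrak a=\h+\C e+\C f$, and $l=\lambda(h)$. If $l\in\Z_{\geq0}$, the two modules are isomorphic. Otherwise the highest weight vector $v$ generates a simple Verma module $Y$ over $\mathfrak a$.

Choose $x\notin\Z\cup(l+\Z)$. By (\ref{Equation: sl2}), the module $Y'=\cD_f^xY$ is simple and $e$ is bijective on it. The vector $w=e^{x-l}f^xv\in\cD_e^{x-l}Y'$ has weight $\sigma\lambda$. The Casimir element $h^2-2h+4ef$ acts by $l^2+2l$, and $hw=-lw$. So $efw=0$, and hence $fw=0$. Since $l\notin\Z_{\geq0}$, the vector $w$ generates a simple $\mathfrak a$-module. Now apply Lemma \ref{Lemma: lifting} twice.
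\end{proof}

\begin{lemma}\label{Lemma: Knuth}
Let $n=3$, and let $a$ and $b$ be the left and right sides of a relation in Theorem \ref{Theorem: Joseph}(b). Then $L(a)$ and $L(b)$ are linked through modules with finite weight multiplicities.
\end{lemma}
\begin{proof}
We have $a_1>a_2\leq a_3$. Let $c$ be the common color, $d=a_1-a_2$, $f_1=E_{21}$, and $f_2=E_{32}$. The highest weight vector $v$ satisfies $f_1^dv=0$, and $f_2$ is injective on $L(a)$. The module is spanned by the vectors $E_{31}^if_2^jf_1^lv$ with $l<d$, so its weight multiplicities are at most $d$. Twisted localization preserves this bound.

Start with the frame $((1,2),3,v)$. Recolor the last bead with a color different from $c$, and swap the two beads. The new vector is $w=f_1^{d+x}f_2^xv$ for some $x\notin\Z$.

We claim that $f_2^dw=0$. Since $(\ad f_1)^{d+1}f_2^d=0$, formula (\ref{Equation: action}) gives $f_2^df_1^{d+x}=f_1^xP(x)$, where $P$ is a polynomial with coefficients in $U$. For $x\in\Z_{\geq0}$ we have Verma's identity
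$$
f_2^df_1^{d+x}f_2^x=f_1^xf_2^{d+x}f_1^d,
$$
and therefore $P(x)f_2^xv=f_2^{d+x}f_1^dv=0$. By (\ref{Equation: action}) again, $P(x)f_2^xv=f_2^xQ(x)$, where $Q$ is a polynomial with coefficients in $\cD_{f_2}L(a)$. It vanishes on $\Z_{\ge0}$, so it is zero, and the claim follows.

Thus the frame is not right free, and we delete its last bead. The remaining bead has a color different from $c$, while both top entries have color $c$. By Lemma \ref{Lemma: moves}(iii) the frame must be left free. Recolor the bead with $c$ and delete it on the right, using Lemma \ref{Lemma: wall}. We obtain a highest weight module for $\fn_{(3,1,2)}$ on which $E_{13}$ is injective.

By Lemma \ref{Lemma: Weyl}, this module is linked to a module $L(b')$ on which $E_{21}$ is injective. In particular, $b'\neq a$. Since $\Ann L(b')=\Ann L(a)$ and the Knuth class of $a$ is $\{a,b\}$, Theorem \ref{Theorem: Joseph} gives $b'=b$.
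\end{proof}

\begin{theorem}\label{Theorem: annihilator}
For simple Gelfand-Tsetlin modules $M$ and $M'$ the following are equivalent:
\begin{itemize}
\item[(i)] $\Ann M=\Ann M'$;
\item[(ii)] $M$ and $M'$ are linked;
\item[(iii)] $M$ and $M'$ are linked through simple Gelfand-Tsetlin modules.
\end{itemize}
\end{theorem}
\begin{proof}
Clearly (iii) implies (ii), and (ii) implies (i) by Lemma \ref{Lemma: socle}(iii). Assume (i). By Theorem \ref{Theorem: realization} and Lemma \ref{Lemma: Weyl}, we may suppose that $M=L(a)$ and $M'=L(b)$. By Theorem \ref{Theorem: Joseph}, we may further suppose that $a$ and $b$ differ by one operation, on a set $J$ of two or three adjacent positions.

The highest weight vector $v$ of $L(a)$ generates a simple $(\g_J+\h)$-module, which is killed by the nilradical of the standard parabolic subalgebra. This module is linked to the corresponding submodule of $L(b)$ through modules with finite weight multiplicities. In case (b) this is Lemma \ref{Lemma: Knuth}. In case (a), with $J=\{i,i+1\}$, it follows from (\ref{Equation: sl2}) applied to $E_{i+1,i}^{a_i-a_{i+1}}v$. Lemma \ref{Lemma: lifting} lifts the chain to a chain from $L(a)$ to $L(b)$. Its terms have finite weight multiplicities, so they are Gelfand-Tsetlin modules.
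\end{proof}

\section{Optimality of the number of localizations}

We attach a local system on the flag variety to a maximally singular Gelfand-Tsetlin module, and show that it has a local monodromy with a large Jordan block. We then bound the Jordan blocks that $r$ localizations can produce. For direct images of $D$-modules and the Riemann-Hilbert correspondence we refer to \cite{HTT}.

\subsection{A maximally singular module}\label{subsection: singular module}
Fix numbers $a_1,\dots,a_n,c_1,\dots,c_{n-1}$ of pairwise different colors, with $\sum_j(a_j+j-1)=0$. Let $v$ be the tableau with $v_{nj}=a_j$ and $v_{kj}=c_k$ for $k<n$. Set $\sm=\ker\chi_v$.

\begin{lemma}\label{Lemma: simple}
The module $U/U\sm$ is a simple Gelfand-Tsetlin $\mathfrak{sl}(n)$-module.
\end{lemma}
\begin{proof}
Let $z$ run over the integral tableaux with zero top row. We use three known facts.
\begin{itemize}
\item[(a)] The module $U/U\sm$ is Gelfand-Tsetlin, and its characters have the form $\chi_{v+z}$, \cite{DFO}.
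\item[(b)] If $\chi_{v+z}=\chi_v$ only for $z=0$, then the generalized $\chi_v$-eigenspace of $U/U\sm$ is spanned by the image of $1$. This is a special case of the multiplicity bound \cite[Theorem 4.12(c)]{FO}; see also \cite[\S1.2]{W}.
\item[(c)] If no two entries in consecutive rows of $v$ have the same color, then the universal tableaux module $V(T(v))$ is simple and attains that bound at every $\chi_{v+z}$, see \cite[Theorems 10 and 11]{EMV} and \cite[\S1]{FGRZ}. By \cite[Theorem 1.1(iv)]{FGRZ}, it is then the only simple module having any of the characters $\chi_{v+z}$.
\end{itemize}
Our tableau satisfies the hypotheses of (b) and (c). By (c), $U/U\sm\neq0$. By (a) and (c), every nonzero submodule has a subquotient isomorphic to $V(T(v))$, and so has the character $\chi_v$. By (b), it contains the image of $1$. The condition on $\sum_ja_j$ says that the identity matrix acts by zero.
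\end{proof}

Let $L$ be a simple highest weight module, for a Borel subalgebra $\fb$, with the same central character as $U/U\sm$. Its highest weight has no integral roots, so $L$ is a Verma module. Let $G_k=GL(k)\subset G=GL(n)$, let $B\subset G$ be the subgroup corresponding to $\fb$, and put $\cB=G/B$. On a group we use the vector fields
$$
\ell(\xi)F(g)=\tfrac{d}{d\tau}F(e^{-\tau\xi}g)\big|_{\tau=0},\qquad \varrho(\xi)F(g)=\tfrac{d}{d\tau}F(ge^{\tau\xi})\big|_{\tau=0}.
$$

A character $\nu$ of $\fb$ defines a sheaf $\sD$ of algebraic twisted differential operators on $\cB$. It acts on the local holomorphic functions $F$ on $G$ with $\varrho(\xi)F=\nu(\xi)F$ for $\xi\in\fb$, and $U$ maps to it through $\ell$. The fiber $\sD\otimes_{\mathcal O_\cB}\C_{B}$ at the base point is a Verma module for $\fb$, and we choose $\nu$ so that it is $L$. Since there are no integral roots, the Beilinson-Bernstein theorem, \cite{BB}, applies. It says that $H^0(\cB,-)$ is an equivalence from quasi-coherent $\sD$-modules to $U$-modules with the central character of $L$, and that higher cohomology vanishes. The module $U/U\sm$ corresponds to the simple $\sD$-module
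$$
\sM=\sD/\sD\sm.
$$

\subsection{Radial components and monodromy}

\begin{proposition}\label{Proposition: big block}
Let $V\subset\cB$ be a sufficiently small dense open set. Then $\sM|_V$ is a nonzero vector bundle with a flat connection. Moreover, there are a nonempty Zariski open set $C\subset\C^\times$ and a morphism $C\to V$ such that the monodromy around $0$ of the pullback of $\sM$ has a Jordan block of size $\binom n3+1$.
\end{proposition}
\begin{proof}
A local section of $G\to\cB$ identifies $\sD$ with the ordinary differential operators. Changing the section tensors $\sM$ with a connection of rank one, which does not affect the sizes of Jordan blocks.

\medskip\noindent{\it Step 1. A transversal slice.} Let $\fb_k^\pm=\h_k+\fn_k^\pm$ be the upper and lower triangular subalgebras of $\gl_k$. Consider the flag in $\C^{k+1}$ defined by the ordered basis $e_1+\dots+e_{k+1},e_1,\dots,e_k$. An element of $\fb_k^-$ that stabilizes it kills the first vector and is diagonal, so it is zero. Hence we can choose $u_k\in G_{k+1}$ such that
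\begin{equation}\label{Equation: transversal}
\fb_k^-\cap\Ad(u_k)\fb_{k+1}^+=0\quad(k<n-1),\qquad \fb_{n-1}^-\cap\Ad(u_{n-1})\fb=0.
\end{equation}

Let $\mathfrak G=\bigoplus_{k=1}^n(\ell_k(\gl_k)\oplus\varrho_k(\gl_k))$ be the Lie algebra of left and right translations on $G_1\times\dots\times G_n$, taken as an abstract direct sum. For $F$ as above put
$$
\Phi(g_1,\dots,g_n)=F(g_1u_1g_2u_2\cdots g_{n-1}u_{n-1}g_n).
$$
Let $\mathfrak s\subset\mathfrak G$ be the subalgebra spanned by $\varrho_n(\fb)$ and by the elements
$$
\varrho_k(\xi)+\ell_{k+1}(\Ad(u_k^{-1})\xi),\qquad \xi\in\gl_k,\ k<n.
$$
These elements kill $\Phi$, and $\varrho_n(\fb)$ acts on $\Phi$ by $\nu$. So $\mathfrak s$ acts on $\Phi$ by a character, which we also denote by $\nu$.

Let $T$ be the product of the diagonal tori of $G_1,\dots,G_{n-1}$, with coordinates $t_{kj}$, and put $\mathfrak t=\bigoplus_{k<n}\ell_k(\h_k)$. Set $y_{kj}=t_{k,j+1}/t_{kj}$. The subalgebra $\mathfrak d_y\subset\mathfrak G$ of fields vanishing at $(t_1,\dots,t_{n-1},1)$ is spanned by $\ell_n(\xi)+\varrho_n(\xi)$, $\xi\in\g$, and, for $k<n$ and $i<j$, by
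$$
\ell_k(h)+\varrho_k(h)\ \ (h\in\h_k),\qquad \ell_k(E_{ij})+\frac{t_{kj}}{t_{ki}}\varrho_k(E_{ij}),\qquad \frac{t_{kj}}{t_{ki}}\ell_k(E_{ji})+\varrho_k(E_{ji}).
$$
These expressions are polynomial in $y$, so they also define $\mathfrak d_0$. We have
$$
\mathfrak d_0\oplus\mathfrak t=\bigoplus_{k<n}\big(\ell_k(\fb_k^+)\oplus\varrho_k(\fb_k^-)\big)\oplus(\ell_n+\varrho_n)(\g).
$$
By (\ref{Equation: transversal}), this space meets $\mathfrak s$ trivially. Since $\dim\mathfrak d_0=\sum_{k\le n}k^2$, $\dim\mathfrak t=\binom n2$, and $\dim\mathfrak s=\sum_{k<n}k^2+\binom{n+1}2$, we get
\begin{equation}\label{Equation: three}
\mathfrak G=\mathfrak d_y\oplus\mathfrak t\oplus\mathfrak s
\end{equation}
for $y=0$, and hence for $y$ in a Zariski neighborhood of $0$. The fields in $\mathfrak s$ are tangent to the fibers of the submersion $(g_k)\mapsto g_1u_1\cdots u_{n-1}g_nB$. Therefore
$$
\varphi:T\to\cB,\qquad t\mapsto t_1u_1\cdots t_{n-1}u_{n-1}B,
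$$
is \'etale wherever (\ref{Equation: three}) holds. There the map $F\mapsto\Phi|_T$ identifies the pullback of $\sD$ with the differential operators on $T$.

\medskip\noindent{\it Step 2. Radial components.} Let $R$ be the local ring of the $y$-space at $0$, with maximal ideal $\mathfrak p$. The decomposition (\ref{Equation: three}) holds over $R$. By the PBW theorem, every $z\in U(\mathfrak G)$ of degree at most $i$ is congruent to a unique $P(z)\in R\otimes S^{\leq i}(\mathfrak t)$ modulo the sum of the right ideal generated by $\mathfrak d_y$ and the left ideal generated by all $\xi-\nu(\xi)$, $\xi\in\mathfrak s$. The element $\ell_k(E_{jj})$ acts on $T$ as $-t_{kj}\partial/\partial t_{kj}$, and $(z\Phi)|_T=P(z)(\Phi|_T)$.

For $k<n$ write $C_{\{1,\dots,k\}}(u)=\sum_{i=0}^kz_{ki}(u+c_k)^{k-i}$. The elements $z_{ki}$ with $1\le i\le k<n$ have degree $i$, and they generate the left ideal $\sD\sm$. Since $z_{ki}$ commutes with the left translations by $G_k$, the function $\ell(z_{ki})F$ corresponds to $\ell_k(z_{ki})\Phi$. So the operators $Q_{ki}=P(\ell_k(z_{ki}))$ are the pullbacks of the operators $\ell(z_{ki})$. In particular, they commute.

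Put $\vartheta_{kj}=\ell_k(E_{jj})-k+j-c_k$. Evaluation on lowest weight vectors shows that
$$
C_{\{1,\dots,k\}}(u)\equiv\prod_{j=1}^k(u+E_{jj}-k+j)\pmod{\fn_k^+U(\gl_k)}.
$$
As $\ell_k(\fn_k^+)\subset\mathfrak d_0$, the value of $Q_{ki}$ at $y=0$ is the $i$th elementary symmetric polynomial in $\vartheta_{k1},\dots,\vartheta_{kk}$. These polynomials form a regular sequence in $\C[\vartheta]$. The quotient by them is the coinvariant algebra $H$ of $S_1\times\dots\times S_{n-1}$.

\medskip\noindent{\it Step 3. A lattice.} Let $\mathcal A$ be the algebra of operators generated by $R$ and all $\vartheta_{kj}$, filtered by order. Put $\mathcal N=\mathcal A/\sum\mathcal AQ_{ki}$. Then $\C(T)\otimes_R\mathcal N$ is the generic fiber of $\varphi^*\sM$.

The right multiplications by the commuting operators $Q_{ki}$ define a filtered Koszul complex with zeroth homology $\mathcal N$. The associated graded complex is the Koszul complex of their symbols in $R[\vartheta]$. Each of its homogeneous components is a bounded complex of finite free $R$-modules, and by Step 2 its reduction modulo $\mathfrak p$ has homology only in degree $0$. Since $R$ is local, the component itself has homology only in degree $0$, and that homology is free. It follows that $\mathcal N$ is a free $R$-module of rank $\dim H$. Moreover, $\mathfrak p\mathcal A$ is a two-sided ideal with quotient $\C[\vartheta]$, so $\mathcal N/\mathfrak p\mathcal N=H$ as a $\C[\vartheta]$-module. In particular, $\sM$ is generically a connection of rank $\dim H$.

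\medskip\noindent{\it Step 4. The residue.} Choose $t^0\in\varphi^{-1}(V)$ at which (\ref{Equation: three}) holds, and consider the curve $t_{kj}=t^0_{kj}s^j$. Along it every $y_{kj}$ is a constant multiple of $s$, and $s\,d/ds$ corresponds to
$$
\sum_{k,j} j\,t_{kj}\frac{\partial}{\partial t_{kj}}=\text{const}-\eta,\qquad \eta=\sum_{k,j}j\,\vartheta_{kj}.
$$
Thus $\mathcal N$ gives a lattice at $s=0$ on which the connection has a simple pole. The residue is multiplication by $\text{const}-\eta$ on $H$. It has a single eigenvalue, so the monodromy is conjugate to $\exp(-2\pi\sqrt{-1}\,(\text{const}-\eta))$.

The top degree of $H$ is $\sum_{k<n}\binom k2=\binom n3$. The antisymmetrization of $\eta^{\binom n3}$ is a nonzero multiple of
$$
\prod_{k<n}\ \prod_{i<j\leq k}(j-i)(\vartheta_{kj}-\vartheta_{ki}).
$$
On the other hand, a polynomial of this degree that vanishes in $H$ has zero antisymmetrization. So $\eta^{\binom n3}\neq0$ in $H$, and the monodromy has a Jordan block of size $\binom n3+1$. We take for $C$ the set of those $s$ for which $t(s)\in\varphi^{-1}(V)$.
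\end{proof}

\subsection{Twisted localization as a direct image}
Let $K_x=\zeta^x\C[\zeta^{\pm1}]$ be the $D$-module on the line with coordinate $\tau$ on which $\partial_\tau$ acts as $-\zeta$ and $\tau$ acts as $d/d\zeta$. If $x\notin\Z$, then $K_x\simeq\tau^{-x}\C[\tau^{\pm1}]$. If $x\in\Z$, its composition factors are $\C[\tau]$ and the $\delta$-module at $0$.

For root vectors $f_1,\dots,f_r$ put $g(\tau)=e^{\tau_1f_1}\cdots e^{\tau_rf_r}$, and define $\pi:\C^r\to\cB$ by $\pi(\tau)=g(\tau)B$. The lift $g$ trivializes the pullback of the twist. So the direct image $\pi_+$ takes $D$-modules on $\C^r$ to complexes of $\sD$-modules.

\begin{lemma}\label{Lemma: direct image}
Let $K=K_{x_1}\boxtimes\dots\boxtimes K_{x_r}$. Then
$$
\cD_{f_1}^{x_1}\cdots\cD_{f_r}^{x_r}L\simeq H^0(\cB,\mathcal H^0\pi_+K).
$$
\end{lemma}
\begin{proof}
The sheaf $\sD$ is $G$-equivariant, so translation by $g(\tau)$ identifies its fiber at $\pi(\tau)$ with $L$. The space of sections of the transfer bimodule becomes $\C[\tau]\otimes L$. The connection on it is $d+g^{-1}dg$, and $\xi\in\g$ acts by $\Ad(g(\tau)^{-1})\xi$. Since $\C^r$ is affine, the hypercohomology of $\pi_+K$ is computed by the Koszul complex of the commuting operators $\partial_i+g^{-1}\partial_ig$ on $K\otimes L$, placed in degrees $-r,\dots,0$.

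First let $r=1$, and replace $L$ by an arbitrary $U$-module $Y$. The operator is $-\zeta+f$ on $K_x\otimes Y$. It is injective, with cokernel $f^x\C[f^{\pm1}]\otimes_{\C[f]}Y$. The element $\xi$ acts by $e^{-\tau\ad f}\xi$, that is,
$$
\zeta^y\otimes w\ \longmapsto\ \sum_{i\ge0}\binom yi\zeta^{y-i}\otimes\big((-\ad f)^i\xi\big)w.
$$
This is (\ref{Equation: action}), so the cokernel is $\cD_f^xY$.

For general $r$ we have $g^{-1}\partial_1g=\Ad(e^{\tau_2f_2}\cdots e^{\tau_rf_r})^{-1}f_1$. This is the action of $f_1$ on the complex attached to $f_2,\dots,f_r$. By induction, the only hypercohomology is $\cD_{f_1}^{x_1}\cdots\cD_{f_r}^{x_r}L$, in degree $0$. The lemma follows, because $\sD$-modules have no higher cohomology.
\end{proof}

The next lemma is a version of the classical monodromy theorem, see \cite{La}. We need open fibers and twisted coefficients, so we recall the argument.

\begin{lemma}\label{Lemma: monodromy}
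Let $C\subset\C^\times$ be a nonempty Zariski open set. Let $p:Z\to C$ be a smooth algebraic morphism with fibers of dimension $d$, which is a topological fiber bundle. Let $\Lambda$ be a local system of rank one on $Z$. Then the Jordan blocks of the monodromy of $R^ip_*\Lambda$ around $0$ have size at most $d+1$.
\end{lemma}
\begin{proof}
Extend $p$ to a proper morphism $\overline Z\to\mathbb P^1$, where $\overline Z$ is smooth and $\overline Z\setminus Z$ is a divisor with simple normal crossings. Let $\Psi^q$ be the sheaves of nearby cycles, on the fiber $\overline Z_0$, of the derived direct image of $\Lambda$ to $\overline Z$. There is a spectral sequence $H^{i-q}(\overline Z_0,\Psi^q)\Rightarrow H^i(Z_s,\Lambda)$ that commutes with the monodromy $\mathsf T$.

Near a point of $\overline Z_0$ the divisor has an equation $z_1\cdots z_l=0$ with $l\leq d+1$, and $p=z_1^{e_1}\cdots z_l^{e_l}$ with $e_1>0$. The stalk of $\Psi^q$ is the $q$th cohomology of the Milnor fiber in $Z$, with coefficients in $\Lambda$. This fiber is homotopy equivalent to a disjoint union of real tori of dimension $l-1$. So $\Psi^q=0$ for $q>d$.

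The operator $\mathsf T^{e_1}$ is induced by a full rotation of $z_1$. Since $\Lambda$ has rank one, it acts on the stalk by a nonzero scalar, which depends only on the component $z_1=0$. Hence there is a polynomial $P$ without multiple roots such that $P(\mathsf T)$ kills all $\Psi^q$. The spectral sequence has at most $d+1$ nonzero rows, so $P(\mathsf T)^{d+1}$ kills $H^i(Z_s,\Lambda)$.
\end{proof}

\begin{theorem}\label{Theorem: optimal}
Suppose that the simple Gelfand-Tsetlin module $U/U\sm$ is a subquotient of $\cD_{f_1}^{x_1}\cdots\cD_{f_r}^{x_r}L$, where $L$ is a simple highest weight module for some Borel subalgebra and $f_1,\dots,f_r$ are root vectors. Then $r\geq\binom{n+1}3$.
\end{theorem}
\begin{proof}
Twisted localization preserves the central character, so $L$ is as in \S\ref{subsection: singular module}. By Lemma \ref{Lemma: direct image}, $\sM$ is a subquotient of $\mathcal H^0\pi_+K$. Every composition factor of $K$ is the direct image of a regular connection $\mathcal E$ of rank one on a subvariety $Z\subset\C^r$ that is a product of copies of $\C^\times$, $\C$, and $\{0\}$. Since $\sM$ is simple, the long exact sequences show that it is a subquotient of $\mathcal H^i(\pi|_Z)_+\mathcal E$ for some $i$, $Z$, and $\mathcal E$. By Proposition \ref{Proposition: big block}, $\sM$ is nonzero at the generic point. So $\pi|_Z$ is dominant.

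By generic smoothness and \cite{V}, there is a dense open set $V\subset\cB$ over which $\pi|_Z$ is smooth and is a topological fiber bundle. Its fibers have dimension
$$
d=\dim Z-\dim\cB\leq r-\binom n2.
$$
Shrink $V$ so that Proposition \ref{Proposition: big block} applies and $G\to\cB$ has a section over $V$. This section and the lift $g$ give two trivializations of the twist on $\pi^{-1}(V)$. They differ by a product of complex powers of invertible regular functions. So over $V$ the twisted direct image of $\mathcal E$ is the ordinary direct image of another regular connection of rank one.

By the Riemann-Hilbert correspondence, the local system of $\sM|_V$ is therefore a subquotient of $R^{i+d}(\pi|_Z)_*\Lambda$ for a local system $\Lambda$ of rank one on $Z\cap\pi^{-1}(V)$. Pull it back to the curve $C$ of Proposition \ref{Proposition: big block}. Jordan blocks do not grow in subquotients, so Lemma \ref{Lemma: monodromy} gives $\binom n3+1\leq d+1$. Hence
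$$
r\geq\binom n3+\binom n2=\binom{n+1}3.\qedhere
$$
\end{proof}

Theorems \ref{Theorem: realization} and \ref{Theorem: optimal} together give the exact answer.

\begin{corollary}
For every $n\geq2$, the least $r$ such that each simple Gelfand-Tsetlin $\mathfrak{sl}(n)$-module is a subquotient of a module obtained from a simple highest weight module by at most $r$ twisted localizations along root vectors is $\binom{n+1}3$. The number is the same if ``subquotient'' is replaced by ``submodule''.
\end{corollary}

\begin{thebibliography}{KTWWY}

\bibitem[BB]{BB} A. Beilinson, J. Bernstein, Localisation de $\mathfrak g$-modules, C. R. Acad. Sci. Paris 292 (1981), 15--18.

\bibitem[Br]{Br} J. Brundan, M\oe glin's theorem and Goldie rank polynomials in Cartan type A, Compos. Math. 147 (2011), 1741--1771; arXiv:1010.0640.

\bibitem[CM]{CM} W. Casselman, D. Mili\v ci\'c, Asymptotic behavior of matrix coefficients of admissible representations, Duke Math. J. 49 (1982), 869--930.

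\bibitem[De]{De} V. Deodhar, On a construction of representations and a problem of Enright, Invent. Math. 57 (1980), 101--118.

\bibitem[DFO]{DFO} Y. Drozd, V. Futorny, S. Ovsienko, Harish-Chandra subalgebras and Gelfand-Zetlin modules, in: Finite-dimensional algebras and related topics (Ottawa, 1992), Kluwer, 1994, 79--93.

\bibitem[EMV]{EMV} N. Early, V. Mazorchuk, E. Vishnyakova, Canonical Gelfand-Zeitlin modules over orthogonal Gelfand-Zeitlin algebras, arXiv:1709.01553.

\bibitem[Fe]{Fe} S. Fernando, Lie algebra modules with finite-dimensional weight spaces, I, Trans. Amer. Math. Soc. 322 (1990), 757--781.

\bibitem[FGR]{FGR} V. Futorny, D. Grantcharov, L. E. Ramirez, Classification of simple Gelfand-Tsetlin modules of $\mathfrak{sl}(3)$, arXiv:1812.07137.

\bibitem[FGRZ]{FGRZ} V. Futorny, D. Grantcharov, L. E. Ramirez, P. Zadunaisky, Bounds of Gelfand-Tsetlin multiplicities and tableaux realizations of Verma modules, arXiv:1811.07992.

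\bibitem[FHR]{FHR} V. Futorny, O. A. Hern\'andez Morales, L. E. Ramirez, Simple modules for affine vertex algebras in the minimal nilpotent orbit, arXiv:2002.05568.

\bibitem[FK]{FK} V. Futorny, L. K\v ri\v zka, Twisting functors and Gelfand-Tsetlin modules over semisimple Lie algebras, arXiv:1902.02269.

\bibitem[FO]{FO} V. Futorny, S. Ovsienko, Fibers of characters in Gelfand-Tsetlin categories, Trans. Amer. Math. Soc. 366 (2014), 4173--4208.

\bibitem[GHN]{GHN} D. Grantcharov, J. T. Hartwig, K. Nguyen, Simple weight modules of $\mathfrak{sl}_3$, arXiv:2612.00426.

\bibitem[HTT]{HTT} R. Hotta, K. Takeuchi, T. Tanisaki, $D$-modules, perverse sheaves, and representation theory, Progr. Math. 236, Birkh\"auser, 2008.

\bibitem[Jo]{Jo} A. Joseph, Sur la classification des id\'eaux primitifs dans l'alg\`ebre enveloppante de $\mathfrak{sl}(n+1,\C)$, C. R. Acad. Sci. Paris 287 (1978), A303--A306.

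\bibitem[KTWWY]{KTWWY} J. Kamnitzer, P. Tingley, B. Webster, A. Weekes, O. Yacobi, On category $\mathcal O$ for affine Grassmannian slices and categorified tensor products, Proc. London Math. Soc. 119 (2019), 1179--1233.

\bibitem[Ka]{Ka} N. Katz, Rigid local systems, Ann. of Math. Stud. 139, Princeton Univ. Press, 1996.

\bibitem[La]{La} A. Landman, On the Picard-Lefschetz transformation for algebraic manifolds acquiring general singularities, Trans. Amer. Math. Soc. 181 (1973), 89--126.

\bibitem[MFF]{MFF} F. Malikov, B. Feigin, D. Fuchs, Singular vectors in Verma modules over Kac-Moody algebras, Funct. Anal. Appl. 20 (1986), 103--113.

\bibitem[M]{M} O. Mathieu, Classification of irreducible weight modules, Ann. Inst. Fourier 50 (2000), 537--592.

\bibitem[Mo]{Mo} A. Molev, Yangians and classical Lie algebras, Math. Surveys Monogr. 143, Amer. Math. Soc., 2007.

\bibitem[SW]{SW} T. Silverthorne, B. Webster, Gelfand-Tsetlin modules: canonicity and calculations, arXiv:2011.06029.

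\bibitem[V]{V} J.-L. Verdier, Stratifications de Whitney et th\'eor\`eme de Bertini-Sard, Invent. Math. 36 (1976), 295--312.

\bibitem[W]{W} B. Webster, Gelfand-Tsetlin modules in the Coulomb context, arXiv:1904.05415.

\end{thebibliography}

\end{document}
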